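\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\newword}[1]{\textbf{#1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\FP}{\mathit{FP}}

\begin{document}

\title{Torsion-free simple subgroups of Thompson's group $T$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Thompson's group $T$ contains a torsion-free simple group of type~$F_\infty$, and for every $n\geq 1$ a torsion-free simple group that has type $F_n$ but not type~$\FP_{n+1}$. In particular, there exist finitely presented torsion-free simple groups of $C^\infty$ diffeomorphisms of the circle. Each example is the commutator subgroup of a group of piecewise-linear homeomorphisms preserving a lamination, whose elements we describe using pairs of directed plane trees.
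\end{abstract}

\maketitle

\section{Introduction}

Thompson's groups $T$ and $V$, which act on the circle and on the Cantor set, were the first infinite groups known to be both simple and finitely presented. Many relatives have been found since. Most of them share two features with the originals: they have a great deal of torsion, and they have type~$F_\infty$.

Neither feature is forced by simplicity. Finitely presented torsion-free simple groups were constructed by Burger and Mozes~\cite{burger-mozes} as lattices in products of trees, and by Hyde and Lodha~\cite{hyde-lodha} as groups of piecewise-linear homeomorphisms. Simple groups of type $F_n$ but not $F_{n+1}$ were constructed by Skipper, Witzel, and Zaremsky~\cite{swz}, with further families due to Belk and Zaremsky~\cite{belk-zaremsky} and to Llosa Isenrich, Schesler, and Wu~\cite{lisw}. However, none of these constructions takes place inside~$T$. The groups in the last three papers contain every finite group, so they cannot act faithfully on the circle. The Hyde--Lodha groups do act on the circle, but they rely on a group of slopes of rank two, and the Stein group $F_{2,3}$ with such slopes does not even embed in~$V$~\cite{hsz}.

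This leaves two basic problems about the simple groups inside~$T$. Can a finitely presented simple subgroup of $T$ be torsion-free? And can it fail to have type~$F_\infty$? We do not know of a place where they are posed in print, but to our knowledge both have remained open, even with $T$ replaced by $V$ or by the group of $C^\infty$ diffeomorphisms of the circle.

In this paper we answer both questions affirmatively, using one family of groups. For each $n\in\{1,2,\ldots,\infty\}$ we define a subgroup $G_n$ of~$T$, and we prove that its commutator subgroup is torsion-free, simple, and of type~$F_n$, and that it is not of type $\FP_{n+1}$ when $n$ is finite (Theorem~\ref{thm:main}). By a theorem of Ghys and Sergiescu~\cite{ghys-sergiescu}, all of these groups act smoothly on the circle.

The key idea is taken from Belk and Forrest~\cite{basilica}, who obtained a virtually simple subgroup $T_B$ of $T$ by requiring homeomorphisms to preserve the basilica lamination. We use a lamination to control torsion. An element of finite order must be a symmetry of a finite tree dual to the lamination, and we decorate our trees so that they have no symmetries. The difficulty is to do this while keeping a finite presentation. The group $T_B$ itself has torsion and is not finitely presented~\cite{witzel-zaremsky}. The related airplane and dendrite groups have type~$F_\infty$~\cite{perego-tarocchi}, but they also have torsion. Our main new ingredient is a subdivision rule under which all directed pieces of the trees become equivalent, although no tree acquires a symmetry (Theorem~\ref{thm:blocks}).

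Several other ideas are borrowed. The groups $G_n$ are variants of the rearrangement groups of~\cite{rearrangement}, where finite subgroups are identified with groups of graph automorphisms. Our cube complex is modeled on those of Farley~\cite{farley} and Guba and Sapir~\cite{guba-sapir}. The latter authors deduce type $F_\infty$ from having finitely many equivalence classes of paths, and we follow their use of redundant relations and retractions; see Golan~\cite{golan} for a converse among closed subgroups of~$F$. The weights that limit our finiteness properties imitate the groups of Stallings and Bieri~\cite{bieri}, and their analogues in Thompson's group~$F$~\cite{bgk}.

The sections are arranged in the following way. Section~2 collects the results that we quote. Section~3 introduces tree diagrams and the lamination, and Section~4 defines $G_n$ and shows that it is torsion-free. Section~5 establishes the transitivity properties of~$G_n$. We prove in Section~6 that $G_n$ has type~$F_n$, and in Section~7 that it does not have type~$\FP_{n+1}$. Section~8 treats the commutator subgroup.

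\bigskip
\section{Thompson's Group $T$ and Finiteness Properties}

Here we recall the background that will be used later. References for this material are \cite{cannon-floyd-parry} and~\cite{geoghegan}.

A \newword{dyadic subdivision} of $S^1=\R/\Z$ is a subdivision into finitely many intervals of the form $[a/2^m,(a+1)/2^m]$. \newword{Thompson's group $\boldsymbol{T}$} consists of the orientation-preserving homeomorphisms that carry the intervals of one dyadic subdivision linearly onto those of another. It is topologically conjugate to a group of $C^\infty$ diffeomorphisms~\cite{ghys-sergiescu}.

A group has \newword{type $\boldsymbol{F_q}$} if it acts freely and cocompactly on a $(q-1)$-connected CW complex, and \newword{type $\boldsymbol{F_\infty}$} if it has type $F_q$ for all~$q$. Type $F_1$ is finite generation, type $F_2$ is finite presentability, and type $F_q$ implies the homological property~$\FP_q$. If $H$ is finitely generated, its \newword{Rips complex} $P_s(H)$ has a simplex for each subset of $H$ of diameter at most $s$ in a fixed left-invariant word metric.

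\begin{theorem}\label{thm:facts}
Let $q\geq 1$ be finite.
\begin{enumerate}
\item A retract of a group of type $F_q$ has type $F_q$, and type $F_q$ is a quasi-isometry invariant \cite{alonso}.\smallskip
\item Suppose $H$ acts on a $(q-1)$-connected complex with finitely many orbits of cells, and all cell stabilizers have type~$F_q$. Then $H$ has type~$F_q$ \cite{brown,geoghegan}.\smallskip
\item If $H$ has type $\FP_q$, then for each $s$ there is an $s'\geq s$ for which the map $\widetilde H_{q-1}(P_s(H))\to \widetilde H_{q-1}(P_{s'}(H))$ is zero \cite{brown}.\smallskip
\item If $N\trianglelefteq H$ has type $\FP_q$ and $H/N$ is finitely generated and abelian, then $H$ has type $\FP_q$ \cite{bieri}.\smallskip
\item Let $H_0,\ldots,H_m$ have type $F_q$, where $m\geq q$. If a homomorphism from $H_0\times\cdots\times H_m$ to an abelian group is surjective on each factor, then its kernel has type~$F_q$.\smallskip
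\item The universal cover of a connected cube complex whose vertex links are flag simplicial complexes is CAT(0), and hence contractible. (This is Gromov's criterion; see \cite[Appendix~B]{leary} for infinite dimension.)
\end{enumerate}
\end{theorem}

Part (5) combines two standard results. The kernel has type $F_q$ provided that every nonzero real character vanishing on it lies in the invariant~$\Sigma^q$ \cite{bieri-renz,renz}. Such a character is nonzero on at least $q+1$ factors, so it lies in $\Sigma^q$ by Meinert's inequality \cite{gehrke,bieri-geoghegan}.

We also use a connectivity criterion, which is a variant of the one for grounded flag complexes in~\cite{rearrangement}. Simplices are regarded as sets of vertices.

\begin{lemma}\label{lem:ground}
Let $\sigma$ be a simplex of a finite simplicial complex~$L$. Suppose that each vertex $u$ of $L$ is assigned a set $b(u)\subseteq\sigma$ with at most $c$ elements, and that
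\[
\tau\,\cup\,\Bigl(\sigma\setminus\bigcup_{u\in\tau}b(u)\Bigr)
\]
is a simplex of $L$ whenever $\tau$ is. If $|\sigma|>cq$, then $L$ is $(q-1)$-connected.
\end{lemma}
\begin{proof}
We use induction on $q$, and then on the number of vertices outside~$\sigma$. The claim is clear if $q=0$ or $L=\sigma$. Otherwise choose a vertex $u\notin\sigma$. The complex obtained by deleting $u$ satisfies the same hypotheses, so it is $(q-1)$-connected. The link of $u$ satisfies them with $\sigma\setminus b(u)$ and $q-1$ in place of $\sigma$ and~$q$, so it is $(q-2)$-connected. Coning off this link preserves $(q-1)$-connectedness.
\end{proof}

\bigskip
\section{Tree Diagrams}

For the rest of the paper we fix $n\in\{1,2,\ldots,\infty\}$. Let $d=n+1$ if $n$ is finite, and let $d=2$ if $n=\infty$.

\begin{definition}
A \newword{flow tree} is a finite plane tree with directed edges, having at least one edge, in which each vertex is either a leaf or one of the following:
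\begin{enumerate}
\item a \newword{joint}, with one incoming and one outgoing edge;
\item a \newword{fork}, with one incoming and two outgoing edges;
\item a \newword{merge}, with $d$ incoming edges and one outgoing edge.
\end{enumerate}
Joints, forks, and merges are called \newword{nodes}. Isomorphisms must preserve the directions of the edges and the counterclockwise order at each vertex.
\end{definition}

\begin{lemma}\label{lem:rigid}
A flow tree has no nontrivial automorphisms.
\end{lemma}
\begin{proof}
An automorphism of a finite tree preserves a vertex or an edge. Since edges are directed, it fixes a vertex~$v$. Some edge at $v$ is the only incoming edge or the only outgoing edge there, so this edge is fixed too. The cyclic orders now force every edge to be fixed.
\end{proof}

A \newword{block} is a flow tree with two chosen leaves: an \newword{entry}, whose edge points away from it, and an \newword{exit}, whose edge points toward it. The remaining vertices are \newword{interior}. The edges on the path from the entry to the exit need not all point the same way. A block is \newword{small} if it has one or two nodes.

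A \newword{sub-block} of a flow tree $A$ is a subtree $P$, made into a block, whose interior vertices have the same degree in $P$ as in~$A$. When $A$ is itself a block, we also require that its entry and exit not be interior to~$P$. Replacing a sub-block by any other block produces a flow tree.

\begin{lemma}\label{lem:small}\quad
\begin{enumerate}
\item Every block with at least one node has a small sub-block.\smallskip
\item Fix $m$ and $m'$. Given any $m$ vertices in a flow tree with sufficiently many edges, there are $m'$ pairwise disjoint small sub-blocks that avoid these vertices.
\end{enumerate}
\end{lemma}
\begin{proof}
Declare some leaves of a flow tree $A$ to be \textit{free}, and let $A^\circ$ be the tree obtained by deleting them. In each of the following situations there is a small sub-block whose interior leaves are all free.

\textit{A node $v$ has degree at most one in $A^\circ$.} Take all the edges at~$v$. Choose the entry along an incoming edge and the exit along an outgoing edge, making sure that the non-free neighbor of~$v$, if there is one, is among the two.

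\textit{Two adjacent nodes have degree two in $A^\circ$.} They are the middle vertices of a path of length three in~$A^\circ$. If two consecutive edges of this path point the same way, take all the edges at the node between them. Otherwise the first and third edges point the same way, and we take all the edges at both nodes.

For (1), let every leaf be free except the entry and the exit. If $A$ has only one node then $A$ is small. Otherwise $A^\circ$ either has a third leaf, which is a node of~$A$, or is a path through at least two nodes.

For (2), let every leaf be free. Since degrees are bounded, $A^\circ$ is large when $A$ is. A large tree has many leaves or many adjacent pairs of vertices of degree two, so $A$ has many small sub-blocks. Each of these has bounded size, and each vertex lies in boundedly many of them, so the required sub-blocks can be chosen greedily.
\end{proof}

There are finitely many small blocks up to isomorphism. We list them as $W_i$, where $i$ ranges over $\Z/k\Z$.

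\begin{definition}
A \newword{tree diagram} is a flow tree with a \newword{label} in $\Z/k\Z$ on each edge and, if $n$ is finite, an integer \newword{weight} on each merge. Isomorphisms of tree diagrams must preserve labels and weights.
\end{definition}

We regard each $W_i$ as a tree diagram whose labels and weights are all zero. Every edge of a tree diagram is cut at its midpoint into two \newword{cells}, its \newword{tail} and its \newword{head}. There is one way to subdivide each cell.

\begin{definition}
Let $e$ be an edge from $u$ to $v$ with label~$i$.
\begin{enumerate}
\item The \newword{simple expansion} at the tail of $e$ inserts a new edge with label $i+1$ between $u$ and~$e$:
\[
u\xrightarrow{\;\;i\;\;}v\qquad\text{becomes}\qquad u\xrightarrow{\;i+1\;}\bullet\xrightarrow{\;\;i\;\;}v.
\]
\item The \newword{simple expansion} at the head of $e$ inserts a copy of $W_i$ between $e$ and~$v$, with its exit at~$v$:
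\[
u\xrightarrow{\;\;i\;\;}v\qquad\text{becomes}\qquad u\xrightarrow{\;\;i\;\;}\bullet\,\boxed{\,W_i\,}\,v.
\]
If $v$ has a weight, this weight is increased by~$1$.
\end{enumerate}
An \newword{expansion} is the result of a finite sequence of simple expansions.
\end{definition}

In both cases $\bullet$ is a new joint. The half of $e$ next to this joint counts as a new cell, while the other half of $e$ is untouched. Thus a simple expansion replaces one cell by several children, and the cells of all expansions of a diagram $A$ form a forest under descent. An expansion is determined by the finite set of cells that have been expanded. It follows that any finite collection of expansions has a least common expansion. It also follows that two sequences of simple expansions leading to the same expansion differ by interchanges of consecutive steps at independent cells.

We now pass to the circle. A counterclockwise walk around a tree diagram $A$ passes along each cell twice. The \newword{contour} $C(A)$ is the circle formed from one copy of $[0,1]$ for each passage, and these intervals are the \newword{sides} of the cells. A simple expansion replaces each side of the expanded cell by $m\geq 3$ consecutive sides. We identify these linearly, in the order of the walk, with subintervals of relative lengths
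\[
\frac12,\quad\frac14,\quad\ldots,\quad\frac1{2^{m-1}},\quad\frac1{2^{m-1}}.
\]
In this way every expansion of $A$ has contour $C(A)$. Since children have strictly smaller sides, an expansion is determined by the subdivision of $C(A)$ into its sides.

The \newword{base diagram} $A_0$ consists of a single merge $v_0$ and its $d+1$ edges, with all labels and weights zero. We identify its $4(d+1)$ sides linearly with the intervals of a fixed dyadic subdivision of~$S^1$. The sides of any expansion of $A_0$ then form a dyadic subdivision as well.

A vertex of degree $m$ is passed at $m$ points of the contour, which we call its \newword{corners}. For each node of each expansion of~$A_0$, join consecutive corners by hyperbolic arcs in the unit disk. These arcs do not cross, because the trees are planar, and they form the \newword{lamination} that our group will preserve. A joint contributes a single arc, and a fork or merge contributes an ideal polygon.

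\bigskip
\section{The Group $G_n$}

Pairs of tree diagrams play the role that arc pair diagrams play in~\cite{basilica}.

\begin{definition}
Let $A'$ and $B'$ be expansions of tree diagrams $A$ and~$B$. An isomorphism $A'\to B'$ induces a homeomorphism $f\colon C(A)\to C(B)$ that maps each side of $A'$ linearly to the corresponding side of~$B'$. We call $f$ a \newword{rearrangement} from $A$ to~$B$. We say that $A'$ is \newword{adapted} to~$f$, and we write $B'=f(A')$.
\end{definition}

Let $G=G_n$ be the set of rearrangements from $A_0$ to itself.

\begin{proposition}
Inverses and compositions of rearrangements are rearrangements. In particular, $G$ is a subgroup of\/~$T$.
\end{proposition}
\begin{proof}
Inverses are clear. A simple expansion depends only on the label of the cell and on whether it is a head or a tail. Therefore expanding corresponding cells of $A'$ and $f(A')$ gives isomorphic diagrams that induce the same homeomorphism, and so every expansion of an adapted expansion is adapted. To compose $f$ with~$g$, we expand $A'$ until $f(A')$ is adapted to~$g$, and then compose the two isomorphisms. Finally, each element of $G$ maps one dyadic subdivision linearly to another.
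\end{proof}

A rearrangement takes the corners of a vertex to the corners of a vertex of the same kind. Hence $G$ preserves the lamination, and it permutes the vertices of the expansions of~$A_0$.

\begin{theorem}\label{thm:torsionfree}
The group $G$ is torsion-free.
\end{theorem}
\begin{proof}
Suppose $g\in G$ has finite order, and choose an expansion $A$ of $A_0$ that is adapted to every power of~$g$. Each of the finitely many expansions $g^j(A)$ is adapted to~$g$, and so is their least common expansion~$B$. Now $g(B)$ is an expansion of every $g^{j+1}(A)$, and hence of~$B$. Since $B$ and $g(B)$ have the same number of edges, $g(B)=B$. Thus $g$ is induced by an automorphism of~$B$, and $g=1$ by Lemma~\ref{lem:rigid}.
\end{proof}

\bigskip
\section{Equivalence of Blocks}

Although the individual diagrams are rigid, there are many rearrangements between them. The aim of this section is to make this precise.

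A \newword{block diagram} is a tree diagram on a block, with one additional integer weight at the exit. Expansions at the head of the last edge increase this weight by~$1$, just as they do at a merge. We write $P^w$ for the diagram $P$ with exit weight~$w$. An \newword{equivalence} of block diagrams is a rearrangement induced by an isomorphism that also preserves the entry, the exit, and the exit weight. We write $P^w\sim Q^{w'}$ if an equivalence exists, and we omit superscripts that are zero. Adding the same integer to $w$ and $w'$ does not affect this relation.

Equivalences can be applied inside larger diagrams. Suppose that $P$ is a sub-block of~$A$, and that $f$ is an equivalence from $P^0$ to~$Q^w$. Form $B$ by replacing $P$ with~$Q$, and adding $w$ to the weight of the vertex at the exit of $P$ if that vertex has a weight in~$A$. Then $f$ extends by the identity to a rearrangement from $A$ to~$B$. We call this \newword{substitution}.

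\begin{theorem}\label{thm:blocks}
Any two block diagrams are equivalent.
\end{theorem}
\begin{proof}
Let $[i]$ denote a single edge with label~$i$, and let $PQ$ denote the block obtained by gluing the exit of $P$ to the entry of~$Q$. A tail expansion gives $[i]\sim[i+1][i]$. For any~$m$, two substitutions give
\[
[i+m+1][i]\;\sim\;[i+m+1][i+m][i]\;\sim\;[i+m][i].
\]
Since labels are read modulo~$k$, it follows that
\[
[j][i]\sim[i]\qquad\text{for all $i$ and $j$.}\tag{1}
\]
The edges at the entry and exit of $W_i$ have label~$0$, so (1) implies that $[i]W_i\sim W_i$ and $W_i[0]\sim W_i$. A head expansion therefore gives
\[
[i]^0\;\sim\;\bigl([i]W_i\bigr)^1\;\sim\;W_i^1.\tag{2}
\]
We substitute (2) for the first edge of $[i][0]$. This edge ends at a joint, which has no weight, so
\[
[0]\;\sim\;[i][0]\;\sim\;W_i[0]\;\sim\;W_i.\tag{3}
\]
Together, (2) and (3) show that $[i]^w\sim W_i^{w+1}\sim[0]^{w+1}$ for all $i$ and~$w$. Taking $i=0$, we see that all of the $[0]^w$ are equivalent. Hence all block diagrams of the form $[i]^w$ or $W_i^w$ are equivalent.

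By substitution, we can now change the label of any edge. We can also change the weight of any merge, by working on one of its incoming edges. Consequently any small sub-block can be turned into a copy of some~$W_i$, and then into a single edge. By Lemma~\ref{lem:small}(1) and induction on the number of edges, every block diagram is equivalent to~$[0]$.
\end{proof}

Let $X$ be the set of all joints of all expansions of~$A_0$. A joint $x\in X$ cuts any expansion that contains it into a \newword{forward part}, containing its outgoing edge, and a \newword{backward part}. Accordingly, its two corners cut $S^1$ into closed intervals $I_x^+$ and~$I_x^-$. We call these \newword{branch intervals}, of positive and negative \newword{sign}. Note that $g(I_x^\pm)=I_{g(x)}^\pm$ for all $g\in G$. If $I$ is a branch interval, let $G(I)$ be the group of elements of $G$ that are the identity outside~$I$.

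\begin{corollary}\label{cor:transitive}\quad
\begin{enumerate}
\item $G$ acts transitively on $X$, and has finitely many orbits on $X^m$ for each~$m$.\smallskip
\item Every open interval in $S^1$ contains branch intervals of both signs. Hence every proper closed subset of $S^1$ lies in the interior of a branch interval of either sign.\smallskip
\item Let $I\subsetneq J$ be branch intervals of the same sign, and suppose $g\in G$ satisfies $g(I)\subsetneq J$. Then some element of $G(J)$ agrees with $g$ on~$I$.\smallskip
\item $G(J)$ is nontrivial for every branch interval~$J$.
\end{enumerate}
\end{corollary}
\begin{proof}
(1) Following the arrows from $x$ leads to a leaf, so the forward part at $x$ can be made into a block with entry~$x$. Similarly, the backward part can be made into a block with exit~$x$. Given two joints, we glue an equivalence of their forward parts to an equivalence of their backward parts. The result is an element of $G$ taking one joint to the other.

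Given a tuple in $X^m$, mark its entries in an expansion of~$A_0$. As long as the diagram is large, Lemma~\ref{lem:small}(2) provides a small sub-block avoiding the marks, and we can replace it by a single edge. Afterwards we can change all the weights to zero. This gives a rearrangement to one of finitely many marked diagrams, and two tuples that lead to the same marked diagram lie in the same orbit.

(2) An open interval contains a side of some cell. After expanding this cell we find an entire edge that runs along it in the same direction. Tail expansions then produce such edges with every label, and head expansions produce a copy of every~$W_i$. The blocks with one fork or one merge include blocks with an extra edge on either side, pointing in either direction. So we can find an edge ending in a leaf, with either direction, all of whose sides lie in the given interval. Creating a joint on this edge gives the required branch interval.

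(3) Suppose $I=I_y^+$ and $J=I_x^+$. In an expansion containing $x$ and~$y$, the part between them is a block with entry $x$ and exit~$y$. The same holds for $x$ and~$g(y)$. We use an equivalence between these two blocks, together with the identity on $I_x^-$ and $g$ on~$I_y^+$. For negative signs, interchange entries and exits.

(4) By (2), $J$ properly contains two disjoint branch intervals with the same sign as~$J$. By (1) and (3), some element of $G(J)$ takes one to the other.
\end{proof}

\begin{remark}
For the basilica, the number of arcs separating two gaps is finite and invariant, so $T_B$ has infinitely many orbits on pairs of gaps. Theorem~\ref{thm:blocks} rules out any invariant of this kind for~$G$.
\end{remark}

\bigskip
\section{A Cube Complex}

For a finite set $S\subseteq X$, let $G_S$ be the subgroup of $G$ that fixes each joint in~$S$. This section is devoted to the following result.

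\begin{theorem}\label{thm:Fn}
Each group $G_S$ has type $F_n$. In particular, $G$ has type~$F_n$.
\end{theorem}

A large diagram need not admit many inverses of simple expansions, so we add some redundant moves. A \newword{marked diagram} is a tree diagram together with an injection from $S$ to its set of joints. There are three kinds of \newword{forward moves} on marked diagrams:
\begin{enumerate}
\item[(i)] Perform a simple expansion at a cell.
\item[(ii)] Replace an edge with label $0$ by a small block, whose edges may have any labels and whose merges have weight zero. No existing weight is changed.
\item[(iii)] Choose an edge that ends at a weighted vertex, and add $1$ to that weight. Different edges give different moves.
\end{enumerate}
A \newword{backward move} undoes a specified forward move. In particular, a backward move cannot delete a marked vertex or a vertex of nonzero weight.

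The \newword{support} of a forward move is the cell in (i), or the two cells of the edge in (ii) and~(iii). The support of a backward move consists of the cells that the forward move produced, which for (iii) are the same two cells. Only finitely many moves are available at each diagram, and there is a bound $c$ on the number of vertices in the support of a move.

Each support is a subtree, attached to the rest of the diagram at no more than two of its leaves, which may be midpoints of edges. Every cell at a deleted vertex belongs to the support. The weight of a surviving vertex changes by at most~$1$, and only if the support contains the head of an edge entering that vertex. Call a set of moves \newword{independent} if no cell lies in two of their supports. By these observations, the moves in an independent set can be performed in any order, with the same result.

We form a cube complex with one vertex for each isomorphism class of marked diagrams. It has one cube for each vertex and each independent set of forward moves at that vertex, and the corners of the cube are obtained by performing subsets of these moves. This is unambiguous by Lemma~\ref{lem:rigid}. Fix an expansion $A$ of $A_0$ containing~$S$, regard it as a marked diagram, and let $K$ be the component of the complex that contains~$A$.

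\begin{lemma}\label{lem:aspherical}
The universal cover $\widetilde K$ is CAT(0).
\end{lemma}
\begin{proof}
A corner of a cube at a vertex $B$ determines an independent set of forward and backward moves at~$B$. Every such set comes from exactly one corner, since we recover the cube by performing the backward moves. Thus the link of $B$ is the simplicial complex of independent sets of moves. Independence is a pairwise condition, so the link is flag, and Theorem~\ref{thm:facts}(6) applies.
\end{proof}

\begin{lemma}\label{lem:morse}
The group $\pi_1(K,A)$ has type $F_n$.
\end{lemma}
\begin{proof}
Let $q=n$ if $n$ is finite, and let $q\geq1$ be arbitrary otherwise. Define the \textit{height} of a diagram to be its number of edges plus the sum of the absolute values of its weights. Let $\widetilde K_N$ be the union of the cubes of $\widetilde K$ whose vertices all have height at most~$N$. Since $\pi_1(K,A)$ acts freely and cocompactly on~$\widetilde K_N$, it suffices to show that $\widetilde K_N$ is $(q-1)$-connected for large~$N$.

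Starting from $\widetilde K_N$, add the remaining vertices one at a time, in a well-order along which height never decreases. Add each cube as soon as all its vertices are present. Adding a vertex $B$ cones off a copy of a subcomplex $L$ of its link. The simplices of $L$ are the independent sets of moves all of whose nonempty subsets lead to earlier vertices. We will show that $L$ is $(q-1)$-connected when $N$ is large. The inclusion of $\widetilde K_N$ into the contractible complex $\widetilde K$ is then $q$-connected, which proves the lemma.

\medskip\noindent\textit{Case 1: $B$ has $cq+1$ disjoint small sub-blocks that avoid the marks.}\\
In each of these sub-blocks we choose one move that lowers the height. If some node of the sub-block has nonzero weight, we move that weight toward zero by a move of kind~(iii). Otherwise we collapse the sub-block by a backward move of kind~(ii). The chosen moves form a simplex $\sigma$ of~$L$.

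For a move $u$ in $L$ but not in $\sigma$, let $b(u)$ consist of the members of $\sigma$ whose supports share a vertex with the support of~$u$. For $u\in\sigma$, let $b(u)=\emptyset$. Then $|b(u)|\leq c$. Let $\tau$ be a simplex of~$L$. A member of $\sigma$ that lies neither in $\tau$ nor in any $b(u)$ with $u\in\tau$ shares no vertex with the other moves under consideration. It therefore lowers the height no matter which of them have been performed. No subset of $\tau$ raises the height, so adding all such members to $\tau$ gives a simplex of~$L$. By Lemma~\ref{lem:ground}, $L$ is $(q-1)$-connected.

\medskip\noindent\textit{Case 2: $B$ has no such collection of sub-blocks.}\\
By Lemma~\ref{lem:small}(2), the number of edges of $B$ is bounded independently of~$N$. If $N$ is large, some merge $v$ must therefore have a weight of absolute value greater than~$d$. In particular $n$ is finite, and $d=q+1$. Let $\sigma$ consist of the $d$ moves of kind (iii) that bring this weight toward zero, one for each edge entering~$v$.

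No move can delete~$v$, so the support of any move has cells in at most one of these $d$ edges. For $u\notin\sigma$, let $b(u)$ consist of the corresponding member of~$\sigma$, if there is one. For $u\in\sigma$, let $b(u)=\emptyset$. An independent set of moves changes the weight of $v$ by at most~$d$, so it never changes the sign. Hence each member of $\sigma$ lowers the height regardless of which independent moves accompany it. Lemma~\ref{lem:ground} now applies with $1$ in place of~$c$, and again $L$ is $(q-1)$-connected.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Fn}]
By Lemma~\ref{lem:morse} and Theorem~\ref{thm:facts}(1), it is enough to show that $G_S$ is a retract of $\pi_1(K,A)$. We compose paths from right to left.

First we assign a rearrangement to each forward move. For a simple expansion we use the identification of the two contours. For the other kinds, we use Theorem~\ref{thm:blocks} to fix an equivalence from $[0]^0$ to each $P^0$ that occurs in~(ii), and from each $[i]^0$ to~$[i]^1$, and we substitute these. All of these rearrangements preserve the marks, and those assigned to independent moves commute. We obtain a homomorphism $\rho\colon\pi_1(K,A)\to G_S$.

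Conversely, let $g\in G_S$, and choose an expansion $A'$ of $A$ such that $A'$ is adapted to $g$ and $g(A')$ is also an expansion of~$A$. Then $A'$ and $g(A')$ are isomorphic marked diagrams, so they give the same vertex of~$K$. Let $\theta(g)$ be the loop that runs from $A$ to $A'$ along simple expansions, and then returns from $g(A')$ to $A$ by undoing simple expansions.

The order of the simple expansions does not affect the homotopy class, since each interchange is a homotopy across a square. Expanding $A'$ further inserts a path followed by its reverse. As any two choices of $A'$ have a common expansion, $\theta(g)$ is well defined. To compare $\theta(hg)$ with $\theta(h)\theta(g)$, choose $A'$ so large that $g(A')$ can be used to compute~$\theta(h)$. The two middle paths then cancel, so $\theta$ is a homomorphism. Finally, $\rho(\theta(g))=g$ by construction.
\end{proof}

\bigskip
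\section{A Product of Trees}

We now show that Theorem~\ref{thm:Fn} is sharp. Throughout this section $n$ is finite, so $d=n+1$.

\begin{theorem}\label{thm:notFP}
The group $G$ does not have type $\FP_{n+1}$.
\end{theorem}

The plan is to map $G$ into a horosphere in a product of $d$ trees, and to find large spheres there that cannot be filled nearby. Arguments of this form are familiar from arithmetic groups; see~\cite{bux-wortman}.

For an embedding $f\colon[0,1]\to S^1$, define $rf$ by $(rf)(t)=f(t/2)$. Consider the graph whose vertices are all such embeddings, with an edge from each $f$ to~$rf$. Each vertex has one outgoing edge, and there are no directed cycles because images shrink. So this graph is a forest. Homeomorphisms of $S^1$ act on it by composition, commuting with~$r$.

Let $u$ be a merge of some expansion of~$A_0$, and number its incoming edges $1,\ldots,d$ counterclockwise from the outgoing edge. When $u$ is created, its weight is zero. At that moment the head of its $j$th incoming edge has one side that begins at a corner of~$u$. Let $\lambda_{u,j}\colon[0,1]\to S^1$ parametrize this side linearly, starting at the corner. After $m_j$ expansions at the head of the $j$th edge, the corresponding side is parametrized by $r^{m_j}\lambda_{u,j}$, and the weight of $u$ is $m_1+\cdots+m_d$. Since rearrangements preserve weights, for each $g\in G$ there are integers $m_j,m_j'\geq0$ with
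\[
g\,r^{m_j}\lambda_{u,j}=r^{m_j'}\lambda_{g(u),j}\quad(1\leq j\leq d),\qquad \sum_j m_j=\sum_j m_j'.\tag{4}
\]
If $u$ does not belong to a given expansion adapted to~$g$, then $u$ is created inside one of its cells, and we may take $m_j=m_j'=0$. Thus for fixed $g$ these integers can be bounded independently of~$u$.

Substitute an equivalence from $[0]^0$ to $[0]^{-1}$ into the $j$th edge entering~$v_0$. This gives a homeomorphism $\alpha_j$ of~$S^1$, supported on the sides of that edge. It is a rearrangement from $A_0$ with any weight $w$ to $A_0$ with weight~$w-1$. If $a$ is sufficiently large, the embeddings $\mu_j=r^a\lambda_{v_0,j}$ satisfy
\[
\alpha_j\mu_j=r\mu_j.
\]
Let $Y_j$ be the tree of our forest that contains~$\mu_j$, and let $\eta_j\colon Y_j\to\R$ be the function that is linear on edges and satisfies $\eta_j(\mu_j)=0$ and $\eta_j(rf)=\eta_j(f)+1$. The product $Y=Y_1\times\cdots\times Y_d$ is a $d$-dimensional CAT(0) cube complex, and we let $\eta=\eta_1+\cdots+\eta_d$.

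\begin{lemma}\label{lem:lipschitz}
The formula
\[
\Psi(g)=\bigl(g\,r^a\lambda_{u,1},\;\ldots,\;g\,r^a\lambda_{u,d}\bigr),\qquad\text{where }u=g^{-1}(v_0),
\]
defines a Lipschitz map $\Psi\colon G\to Y$ with $\eta\circ\Psi=0$.
\end{lemma}
\begin{proof}
By (4), the $j$th coordinate of $\Psi(g)$ lies in $Y_j$, and $\eta_j$ takes the value $m_j'-m_j$ there. These values sum to zero. Now let $\gamma$ be one of finitely many generators of~$G$, and let $u'=\gamma^{-1}(u)$. Applying (4) to~$\gamma$ shows that the distance between $\gamma\lambda_{u',j}$ and $\lambda_{u,j}$ is bounded independently of~$u$. Applying $r^a$ and $g$ does not increase this distance, so $\Psi(g\gamma)$ lies within a bounded distance of~$\Psi(g)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:notFP}]
The open interval $\alpha_j^{-1}\mu_j\bigl((1/2,1)\bigr)$ is disjoint from the image of~$\mu_j$. By Corollary~\ref{cor:transitive}, it supports a nontrivial element $t_j\in G$. Let $\beta_j=\alpha_jt_j^{-1}$. Like $\alpha_j$, this homeomorphism is supported on the sides of the $j$th edge and lowers the weight of $v_0$ by~$1$. Moreover,
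\[
\beta_j\mu_j=r\mu_j\qquad\text{and}\qquad\beta_j^{-1}\mu_j\neq\alpha_j^{-1}\mu_j.
\]
The vertices $\alpha_j^{-m}\mu_j$ and $\beta_j^{-m}\mu_j$ for $m\geq0$ therefore form two rays in $Y_j$ that meet only at~$\mu_j$. Their union is a line~$\ell_j$. We identify $\ell_j$ with~$\R$, taking the first ray to be positive.

For an integer $R>d$, consider the flat
\[
E=(\alpha_1^R\ell_1)\times\ell_2\times\cdots\times\ell_d\;\cong\;\R^d.
\]
On $E$ we have $\eta(p)=R-\sum_j|p_j|$. Let $\Sigma\subset E$ be the $(d-1)$-sphere on which $\eta=0$. For each integer point $p\in\Sigma$, define
\[
g_p=\alpha_1^R\,\zeta_1^{-|p_1|}\cdots\zeta_d^{-|p_d|},\qquad\text{where }\zeta_j=\begin{cases}\alpha_j&\text{if }p_j\geq0,\\ \beta_j&\text{if }p_j<0.\end{cases}
\]
The exponents sum to zero, so $g_p$ preserves the weight of $v_0$ and belongs to~$G$. Factors with different subscripts are supported on different edges. Hence they commute, and $\Psi(g_p)=p$.

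Give $\Sigma$ the standard triangulation by its integer points, in which corresponding coordinates of adjacent vertices differ by at most~$1$. For adjacent $p$ and~$p'$, the element $g_p^{-1}g_{p'}$ is a product of at most $d$ of the $\alpha_j^{\pm1}$ and~$\beta_j^{\pm1}$. So $p\mapsto g_p$ defines a simplicial map $\Sigma\to P_s(G)$ for some $s$ that does not depend on~$R$.

Suppose that $G$ has type $\FP_d$. By Theorem~\ref{thm:facts}(3), the resulting $(d-1)$-cycle is a boundary in $P_{s'}(G)$, where $s'$ does not depend on~$R$. Extend $\Psi$ over $P_{s'}(G)$ by geodesic coning, so that each simplex maps into the convex hull of the images of its vertices. By Lemma~\ref{lem:lipschitz}, the image lies in a region $|\eta|\leq D$, where $D$ does not depend on~$R$. The composition $\Sigma\to P_{s'}(G)\to Y$ takes each simplex of $\Sigma$ into itself, so it is homotopic within $\Sigma$ to the inclusion. Thus $\Sigma$ is null-homologous in the region $|\eta|\leq D$.

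Now take $R>D+d$, and let $o$ be an interior point of the unit cube $[0,1]^d\subset E$. Then $\eta(o)>D$, so $\Sigma$ is null-homologous in $Y\setminus\{o\}$. However, $Y$ is contractible and $o$ is interior to a top-dimensional cube, so
\[
\widetilde H_{d-1}\bigl(Y\setminus\{o\}\bigr)\;\cong\;H_d\bigl(Y,Y\setminus\{o\}\bigr)\;\cong\;\Z.
\]
The ball in $E$ bounded by $\Sigma$ contains $o$ in its interior, so it represents a generator. This is a contradiction.
\end{proof}

\bigskip
\section{The Commutator Subgroup}

It remains to pass from $G$ to its commutator subgroup $G'=[G,G]$. We begin by showing that the abelianization of $G$ is detected in every branch interval.

\begin{lemma}\label{lem:fragment}
The group $G$ is generated by the subgroups $G(I)$. Moreover, each $G(I)$ surjects onto~$G/G'$.
\end{lemma}
\begin{proof}
Let $g\in G$, and choose $y\in X$ with $I_y^+$ so short that $I_y^+\cup g(I_y^+)\neq S^1$. By Corollary~\ref{cor:transitive}(2), this union lies in the interior of some~$I_x^+$. By part (3) of the same corollary, some $h\in G(I_x^+)$ agrees with $g$ on~$I_y^+$. Then $h^{-1}g\in G(I_y^-)$, which proves the first statement.

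Any branch interval $I$ contains branch intervals of both signs, and $G$ is transitive on those of each sign. So every $G(J)$ is conjugate into $G(I)$, and the second statement follows from the first.
\end{proof}

\begin{theorem}\label{thm:simple}
The group $G'$ is simple.
\end{theorem}
\begin{proof}
As in~\cite{basilica}, we use the double commutator argument of Epstein~\cite{epstein}. Let $M$ be the subgroup generated by the groups $[G(I),G(I)]$, which is normal in~$G$. We will show that $M=G'$, and that $M$ lies in every nontrivial normal subgroup of~$G'$.

Let $g\in G(I)$ and $h\in G(J)$. Choose a branch interval $I_1\supsetneq I$ with the same sign as~$I$. Inside its interior, choose a branch interval $I_2$ of that sign which is so short that $I_2\cup J\neq S^1$. By Corollary~\ref{cor:transitive}, some $f\in G(I_1)$ takes $I$ to~$I_2$. Since $f$ and $g$ both lie in $G(I_1)$, the element $fgf^{-1}$ is congruent to $g$ modulo~$M$. But $fgf^{-1}$ and $h$ are supported in a common branch interval, so they commute modulo~$M$. Hence $g$ and $h$ commute modulo~$M$, and Lemma~\ref{lem:fragment} gives $M=G'$.

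Next, let $N$ be a normal subgroup of $G'$ containing an element $f\neq1$. Choose a branch interval $J$ that is disjoint from~$f(J)$. If $g,h\in G(J)\cap G'$, then $[g,f]=gfg^{-1}f^{-1}$ lies in $N$ and agrees with $g$ on~$J$. Therefore
\[
[g,h]\;=\;\bigl[\,[g,f],h\,\bigr]\;\in\;N.
\]
Choose three disjoint branch intervals $I,J_1,J_2$ inside~$J$, where $I$ has whichever sign we like. Given $g,h\in G(I)$, Lemma~\ref{lem:fragment} provides $g_1\in G(J_1)$ and $h_1\in G(J_2)$ such that $gg_1$ and $hh_1$ lie in~$G'$. Then $[g,h]=[gg_1,hh_1]\in N$, so $N$ contains $[G(I),G(I)]$.

Since $G=G'\,G(I)$ and $G(I)$ preserves~$I$, the group $G'$ is transitive on the branch intervals of each sign. It follows that $N$ contains~$M$, so $N=G'$. Finally, $G'\neq1$, because a nontrivial element of $G(I)$ has a conjugate with disjoint support.
\end{proof}

\begin{theorem}\label{thm:commutatorFn}
The group $G'$ has type $F_n$.
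\end{theorem}
\begin{proof}
Fix a finite $q$ with $1\leq q\leq n$, and let $S\subseteq X$ be a finite set with $m\geq q$ elements. Cutting an expansion of $A_0$ at the joints in $S$ divides it into $m+1$ pieces. An element of $G_S$ preserves the part of the circle belonging to each piece, and its restriction to that part extends by the identity to an element of~$G_S$. Thus
\[
G_S=H_0\times\cdots\times H_m,
\]
where $H_i$ is supported on the $i$th piece. Each $H_i$ is a retract of~$G_S$, so it has type $F_q$ by Theorem~\ref{thm:Fn}. Each $H_i$ also contains some~$G(I)$, so it surjects onto~$G/G'$. By Theorem~\ref{thm:facts}(5), the group $G'\cap G_S$ has type~$F_q$.

Now let $\Omega$ be the set of $q$-tuples of distinct elements of~$X$, and let $G'$ act on the join of $q+1$ copies of the discrete set~$\Omega$. This join is $(q-1)$-connected. The stabilizer of a simplex is $G'\cap G_S$ for some $S$ with at least $q$ elements, so it has type~$F_q$. By Corollary~\ref{cor:transitive}(1), $G$ has finitely many orbits of simplices. Since $G=G'\,G_S$, these are also the orbits of~$G'$. Theorem~\ref{thm:facts}(2) completes the proof.
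\end{proof}

We can now assemble the main result.

\begin{theorem}\label{thm:main}
For each $n\in\{1,2,\ldots,\infty\}$, the group $[G_n,G_n]$ is a torsion-free simple subgroup of Thompson's group $T$ of type~$F_n$. If $n$ is finite, it does not have type $\FP_{n+1}$, and hence does not have type~$F_{n+1}$.
\end{theorem}
\begin{proof}
The first sentence follows from Theorems \ref{thm:torsionfree}, \ref{thm:simple}, and~\ref{thm:commutatorFn}. Suppose $n$ is finite. Since $G$ is finitely generated, so is~$G/G'$. If $G'$ had type $\FP_{n+1}$, then $G$ would as well by Theorem~\ref{thm:facts}(4), contradicting Theorem~\ref{thm:notFP}.
\end{proof}

Applying the theorem of Ghys and Sergiescu gives the following consequence.

\begin{corollary}
The group of $C^\infty$ diffeomorphisms of the circle contains a torsion-free simple group of type~$F_\infty$. For each finite $n\geq1$, it also contains a torsion-free simple group of type $F_n$ but not~$F_{n+1}$.
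\end{corollary}

Since $T$ embeds in $V$ and finiteness properties are invariant under quasi-isometry, we obtain one more.

\begin{corollary}
Thompson's groups $T$ and $V$ each contain infinitely many pairwise non-quasi-isometric, finitely presented, torsion-free simple groups.
\end{corollary}

\begin{remark}
The groups of Hyde and Lodha are torsion-free because they act faithfully on the line. Our proof of Theorem~\ref{thm:torsionfree} is of a different nature, and it does not produce such an action. We do not know whether $T$ has a finitely presented simple subgroup that is left-orderable.
\end{remark}

\bigskip
\begin{thebibliography}{99}

\bibitem{alonso} J.~M. Alonso, Finiteness conditions on groups and quasi-isometries, \textit{J. Pure Appl. Algebra} \textbf{95} (1994).

\bibitem{basilica} J.~Belk and B.~Forrest, A Thompson group for the basilica, \textit{Groups Geom. Dyn.} \textbf{9} (2015), arXiv:1201.4225.

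\bibitem{rearrangement} J.~Belk and B.~Forrest, Rearrangement groups of fractals, \textit{Trans. Amer. Math. Soc.} \textbf{372} (2019).

\bibitem{belk-zaremsky} J.~Belk and M.~C.~B. Zaremsky, Twisted Brin--Thompson groups, \textit{Geom. Topol.} \textbf{26} (2022).

\bibitem{bieri} R.~Bieri, \textit{Homological Dimension of Discrete Groups}, Queen Mary College Mathematics Notes, 1976.

\bibitem{bieri-geoghegan} R.~Bieri and R.~Geoghegan, Sigma invariants of direct products of groups, \textit{Groups Geom. Dyn.} \textbf{4} (2010).

\bibitem{bgk} R.~Bieri, R.~Geoghegan, and D.~H. Kochloukova, The Sigma invariants of Thompson's group~$F$, \textit{Groups Geom. Dyn.} \textbf{4} (2010).

\bibitem{bieri-renz} R.~Bieri and B.~Renz, Valuations on free resolutions and higher geometric invariants of groups, \textit{Comment. Math. Helv.} \textbf{63} (1988).

\bibitem{brown} K.~S. Brown, Finiteness properties of groups, \textit{J. Pure Appl. Algebra} \textbf{44} (1987).

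\bibitem{burger-mozes} M.~Burger and S.~Mozes, Lattices in product of trees, \textit{Publ. Math. Inst. Hautes \'Etudes Sci.} \textbf{92} (2000).

\bibitem{bux-wortman} K.-U. Bux and K.~Wortman, Finiteness properties of arithmetic groups over function fields, \textit{Invent. Math.} \textbf{167} (2007).

\bibitem{cannon-floyd-parry} J.~W. Cannon, W.~J. Floyd, and W.~R. Parry, Introductory notes on Richard Thompson's groups, \textit{Enseign. Math.} \textbf{42} (1996).

\bibitem{epstein} D.~B.~A. Epstein, The simplicity of certain groups of homeomorphisms, \textit{Compositio Math.} \textbf{22} (1970).

\bibitem{farley} D.~S. Farley, Finiteness and CAT(0) properties of diagram groups, \textit{Topology} \textbf{42} (2003).

\bibitem{gehrke} R.~Gehrke, The higher geometric invariants for groups with sufficient commutativity, \textit{Comm. Algebra} \textbf{26} (1998).

\bibitem{geoghegan} R.~Geoghegan, \textit{Topological Methods in Group Theory}, Graduate Texts in Mathematics 243, Springer, 2008.

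\bibitem{ghys-sergiescu} \'E.~Ghys and V.~Sergiescu, Sur un groupe remarquable de diff\'eomorphismes du cercle, \textit{Comment. Math. Helv.} \textbf{62} (1987).

\bibitem{golan} G.~Golan, Finiteness properties of closed subgroups of Thompson's group~$F$, arXiv:2609.14702.

\bibitem{guba-sapir} V.~S. Guba and M.~V. Sapir, Diagram groups and directed 2-complexes: homotopy and homology, \textit{J. Pure Appl. Algebra} \textbf{205} (2006).

\bibitem{hyde-lodha} J.~Hyde and Y.~Lodha, Finitely presented simple left-orderable groups in the landscape of Richard Thompson's groups, arXiv:2302.04805.

\bibitem{hsz} J.~Hyde, R.~Skipper, and M.~C.~B. Zaremsky, Action graphs, semiconjugacy, and non-embedding in Thompson's group~$V$, arXiv:2605.20564.

\bibitem{leary} I.~J. Leary, A metric Kan--Thurston theorem, \textit{J. Topol.} \textbf{6} (2013).

\bibitem{lisw} C.~Llosa Isenrich, E.~Schesler, and X.~Wu, Infinitely presented simple groups separated by homological finiteness properties, preprint.

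\bibitem{perego-tarocchi} D.~Perego and M.~Tarocchi, Eventually self-similar groups acting on fractals, arXiv:2412.04138.

\bibitem{renz} B.~Renz, \textit{Geometrische Invarianten und Endlichkeitseigenschaften von Gruppen}, Dissertation, Universit\"at Frankfurt, 1988.

\bibitem{swz} R.~Skipper, S.~Witzel, and M.~C.~B. Zaremsky, Simple groups separated by finiteness properties, \textit{Invent. Math.} \textbf{215} (2019).

\bibitem{witzel-zaremsky} S.~Witzel and M.~C.~B. Zaremsky, The Basilica Thompson group is not finitely presented, \textit{Groups Geom. Dyn.} \textbf{13} (2019).

\end{thebibliography}

\end{document}
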